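# Measure equivalence and commensurability of right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Horbez and Huang determined the right-angled Artin groups that are measure equivalent to a given one with finite outer automorphism group. We extend their theorem to a class that contains all right-angled Artin groups without partial conjugations and all those of dimension two. In this class, measure equivalence is commensurability once vertices with equal stars are identified. We show that this fails for general graphs. We also answer their question on groups defined by trees.

## 1. Introduction

Let $G=G_\Gamma$ be the right-angled Artin group (RAAG) of a nonempty finite simple graph $\Gamma$. Call $\Gamma$ and $G$ *reduced* if distinct vertices have distinct stars. Identifying vertices with equal stars gives a reduced RAAG $G^{\rm red}$. The group $G$ is a graph product of free abelian groups over the reduced graph, so it is measure equivalent (ME) to $G^{\rm red}$ [HH1, Proposition 4].

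**Previous results.** Horbez and Huang [HH1] proved that ME transvection-free RAAGs have isomorphic extension graphs. Escalier and Horbez [EH] extended this to the untransvectable extension graph of reduced RAAGs. They also classified graph products of infinite groups when both graphs have no transvections and no partial conjugations.

The strongest classification we know in which one RAAG is arbitrary is [HH2]: *if $\mathrm{Out}(G)$ is finite, a RAAG $H$ is ME to $G$ if and only if $H^{\rm red}$ is isomorphic to a finite-index subgroup of $G$.* The problem of going beyond finite $\mathrm{Out}$ is posed in [HH1], which asks in particular whether all RAAGs defined by trees of diameter at least 3 are ME.

**New results.** Consider the following condition on $\Gamma$.

> **(E)** For every edge $\{v,w\}$, the graph $\Gamma\setminus(\mathrm{lk}\,v\cap \mathrm{lk}\,w)$ is connected.

**Theorem A.** *Let $G$ and $H$ be RAAGs. Suppose that the graph of $G^{\rm red}$ satisfies (E) or is triangle-free. Then $G$ and $H$ are measure equivalent if and only if $G^{\rm red}$ and $H^{\rm red}$ are commensurable.*

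Nothing is assumed about $H$. Condition (E) passes from a graph to its reduction. Besides all RAAGs of dimension at most two, Theorem A covers the following.

1. *Graphs with no separating star, with arbitrary transvections.* Suppose a reduced graph violates (E) at $\{v,w\}$. A component not containing this edge is a component of both $\Gamma\setminus\mathrm{st}\,v$ and $\Gamma\setminus\mathrm{st}\,w$, so one of these distinct stars separates. When $\mathrm{Out}(G)$ is finite, a RAAG commensurable to $G$ embeds in $G$ with finite index [Hu1, Theorem 1.2], and we recover the theorem of [HH2].
2. *Huang's graphs of type II* [Hu2], for which $\mathrm{lk}\,v\cap\mathrm{lk}\,w$ is non-separating for all $v\ne w$. These may have separating stars.
3. *Graphs whose flag complex is pure and gallery-connected,* such as flag triangulations of connected manifolds. Indeed, the link of an edge contains no face of codimension one.

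RAAGs defined by paths of distinct lengths at least 4 are not commensurable [CKZ]. So the question of [HH1] has a negative answer.

**Corollary B.** *The RAAGs defined by paths of length $n\ge4$ are pairwise not measure equivalent, although they are all quasi-isometric by* [BN].

Some hypothesis is needed in Theorem A, and we do not classify all RAAGs.

**Theorem C.** *There are reduced RAAGs that are measure equivalent but not commensurable.*

**Method.** Section 3 constructs an ME-invariant graph for all reduced RAAGs, following the general strategy of [Ki, HH1, EH]. Section 4 rebuilds the group from this graph, using havens in the sense of Seymour and Thomas [ST]. Section 5 proves a commensurability criterion modelled on Leighton's theorem [Le]; its folding step is inspired by the prime RAAGs of [Hu2]. Section 6 verifies the criterion by mass transport and the Perron–Frobenius theorem. The equations used there are measured analogues of those found for trees in [CKZ].

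## 2. Closed parabolic subgroups

For a set $S$ of vertices of a graph, $S^\perp$ is the set of vertices adjacent to all of $S$. The set of vertices outside $S$ with a neighbour in $S$ is $\partial S$.

We use standard facts about parabolic subgroups, the conjugates of the subgroups $G_S$ (see [HH1, §1.1]). Intersections of parabolics are parabolic, chains of parabolics have bounded length, and each parabolic is closed under taking roots. A parabolic contained in $P$ is parabolic in $P$. Put $(gG_Sg^{-1})^\perp=gG_{S^\perp}g^{-1}$. The normalizer and centralizer of $P$ are
$$N(P)=P\times P^\perp,\qquad C(P)=Z(P)\times P^\perp .$$
The relation $P\le Q^\perp$ is symmetric and is written $P\perp Q$. Every $P$ is the product of $Z(P)$ and a centreless parabolic, namely the product of its noncyclic irreducible factors. The *extension graph* $\Gamma^e$ [KK] is the graph of cyclic parabolics, with adjacency $\perp$.

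Call $P$ *closed* if $P=P^{\perp\perp}$. Every $P^\perp$ is closed, and so is any intersection of closed parabolics. Let $\mathcal K_G$ be the graph of nontrivial irreducible closed parabolics, with adjacency $\perp$. For a generator $v$, the subgroup $k(v)=\langle v\rangle^{\perp\perp}$ belongs to $\mathcal K_G$, because $v$ is isolated in $(\mathrm{lk}\,v)^\perp$. For $F\in\mathcal K_G$ put
$$\tilde F=C(F^\perp)=Z(F^\perp)\times F=C(C(F)).$$

Let $\mathcal F_G\subset\mathcal K_G$ be the subgraph spanned by the free groups. It is determined by the abstract graph $\mathcal K_G$. Indeed, $F_1\le F$ if and only if $\mathrm{lk}\,F\subset\mathrm{lk}\,F_1$, and $F$ is free if and only if it contains no two adjacent vertices.

**Lemma 2.1.** *$\Gamma$ satisfies (E) if and only if, for every edge $\{F_1,F_2\}$ of $\mathcal K_G$, at most one component of $\mathcal K_G\setminus(\mathrm{lk}\,F_1\cap\mathrm{lk}\,F_2)$ contains an edge.*

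*Proof.* Given a closed parabolic $A$, delete from $\Gamma^e$ and $\mathcal K_G$ the vertices contained in $A$. In each remaining $F\in\mathcal K_G$, choose a cyclic parabolic $R_F\not\le A$. The maps $R\mapsto R^{\perp\perp}$ and $F\mapsto R_F$ preserve adjacency, and their composites can only enlarge links. So they induce inverse bijections between the components containing an edge. We may therefore work in $\Gamma^e$.

Assume (E). Up to conjugacy, $A=F_1^\perp\cap F_2^\perp$ equals $G_S$, with $S\subset e^\perp$ for an edge $e$. What remains of each translate $g\Gamma\subset\Gamma^e$ is connected. The translates $g\Gamma$ and $gv\Gamma$ still meet, since $\mathrm{st}\,v\not\subset e^\perp$. So the remaining graph is connected.

Conversely, let $S=e^\perp$, and let $C$ be a component of $\Gamma\setminus S$ not containing $e$. Take $u\in C$ and $A=G_S$. Consider the Bass–Serre tree of $G_{C\cup S}*_{G_S}G_{\Gamma\setminus C}$. Each remaining vertex of $\Gamma^e$ has a nonempty fixed subtree on one side of the base edge. Adjacent vertices have a common fixed point. Hence $e$ and $ueu^{-1}$ lie in different components. ∎

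## 3. Measure equivalence preserves $\mathcal K$

Let $(\Omega,m)$ be a *coupling*: $G\times H$ preserves $m$, and each factor acts freely with a fundamental domain of finite positive measure. Null sets are ignored.

**Theorem 3.1.** *If $G$ and $H$ are reduced, there is an equivariant measurable family of isomorphisms $\theta_\omega:\mathcal K_G\to\mathcal K_H$, $\omega\in\Omega$, which match the cyclic vertices. With $F'=\theta_\omega F$ and $\asymp$ as defined below, $\tilde F\asymp\tilde F'$ and $Z(F^\perp)\asymp Z(F'^\perp)$ at $\omega$.*

Let $P\le G$ and $S\le H$ be parabolic. A set $U\subset\Omega$ *witnesses* $P\prec S$ if $h\in S$ whenever $g\in P$ and $m((g,h)U\cap U)>0$. We say that $P\prec S$ *at* $\omega$ if $\omega$ lies in the essential union of the witnesses. Define $S\prec P$ symmetrically, and write $P\asymp S$ when both hold.

This essential union is also that of the $(P\times S)$-invariant sets $\Sigma$ with $m(\Sigma/S)<\infty$. Indeed, if $U$ is a witness, then $((P\times S)U)/S$ embeds in $\Omega/H$. Conversely, given $\Sigma$, the set $\Phi(\omega)=\{hS:h^{-1}\omega\in\Sigma\}$ is finite, and $\Phi((g,h)\omega)=h\Phi(\omega)$ for $g\in P$. Since $S$ is closed under roots, any subset of $\Sigma$ on which $\Phi$ is constant is a witness.

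The following hold at almost every $\omega$.

* There is a smallest $S=s_\omega(P)$ with $P\prec S$. It is equivariant, so $N(P)\prec N(S)$.
* If $P\prec S\prec P_1$, then $P\le P_1$. Indeed, by Poincaré recurrence in $\Omega/H$, each element of $P$ has a positive power in $P_1$.
* If $P_1,P_2\prec S$ are commuting abelian parabolics, then $P_1P_2\prec S$. Indeed, let $\Omega_0$ be the set where both relations hold. On $L^2(\Omega_0/S)$, the projections onto the $P_i$-invariant vectors commute and preserve strict positivity. So there is a strictly positive $P_1P_2$-invariant $L^2$ function, and we take its superlevel sets.

Thus $\asymp$ is a partial bijection that preserves inclusions, intersections and normalizers.

We need one result on measured groupoids. Let $\rho$ be a strict cocycle from a measured groupoid to a RAAG. A subgroupoid has *support* $P$ if $\rho$ maps it into the parabolic $P$, and maps no restriction of it to a set of positive measure into a smaller parabolic.

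**Support lemma** [HH1, Lemmas 3.7, 3.8, 3.10]. *Every subgroupoid has a support on each piece of some countable partition of the base. If $\mathcal A$ has support $P$ and $\mathcal N$ normalizes $\mathcal A$, then $\rho(\mathcal N)\subset N(P)$. If moreover $\rho$ has trivial kernel, $\mathcal A$ is amenable and $P^\perp$ is abelian, then $\mathcal N$ is amenable.*

We also use two standard facts: the preimage of a normal subgroup under a cocycle is normal, and a groupoid admitting a cocycle with trivial kernel to an abelian group is amenable.

In the next three lemmas, $U$ has positive measure and lies both in a fundamental domain for $G$ and in one for $H$. The restriction of $(G\times H)\ltimes\Omega$ to $U$ has cocycles $\rho_G,\rho_H$ with trivial kernels. For a parabolic $Q\le G$, write $\mathcal Q=\rho_G^{-1}(Q)$. This is a restriction of $Q\ltimes\Omega/H$, so it is nowhere amenable if $Q$ is nonabelian.

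**Lemma 3.2.** *Suppose that $s_\omega(Q^\perp)=S$ on $U$ and that $U$ witnesses $Q^\perp\prec S$. Write $S^\perp=A\times Q'$, with $A$ abelian and $Q'$ centreless. Then $\rho_H(\mathcal Q)\subset N(S)$, and:*

1. *$\mathcal Q\cap\rho_H^{-1}(S)$ is amenable;*
2. *if $\mathcal Q\cap\rho_H^{-1}(Q')$ is trivial, then $\mathcal Q$ is amenable.*

*Proof.* Let $Y$ be the two-sided Bernoulli shift whose alphabet consists of $1$ and the generators of $Q^\perp$. The map $\tau(y,\omega)=(\mathrm{shift}\,y,\,y_0\omega)$ commutes with $Q\times H$. Let $\mathcal N$ be the restriction of $(\mathbb Z\times Q\times H)\ltimes(Y\times\Omega)$ to $Y\times U$. By equivariance of $s_\omega$, its $H$-coordinates lie in $N(S)=S\times A\times Q'$.

Let $\mathcal A\subset\mathcal N$ consist of the arrows with trivial $Q$-coordinate. It is normal and amenable, and its $H$-coordinates lie in $S$. We claim that its support in $H$ is $S$.

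Suppose these coordinates lie in $S_1\le S$ on a set $U_1$ of positive measure. Then $((\mathbb Z\times S_1)U_1)/S_1$ is a $\tau$-invariant subset of $Y\times\Omega/S_1$ of finite positive measure. As in Kakutani's random ergodic theorem, a $\tau$-invariant $L^2$ function is independent of $y$, and hence $Q^\perp$-invariant. (The mean ergodic theorem for $\tau$ shows that it does not depend on $(y_n)_{n<0}$, and for $\tau^{-1}$ that it does not depend on $(y_n)_{n\ge0}$.) So $Q^\perp\prec S_1$ on part of $U$, and $S_1=S$.

Let $\rho:\mathcal N\to\mathbb Z\times S\times A$ be the projection. By the claim and recurrence, $\mathcal A$ has support $\mathbb Z\times S$, whose orthogonal is $A$. The kernel of $\rho$ is trivial on $\mathcal N\cap\rho_H^{-1}(S)$, and in case (2) it is trivial on $\mathcal N$. By the support lemma these groupoids are amenable. They contain $Y\times(\mathcal Q\cap\rho_H^{-1}(S))$ and $Y\times\mathcal Q$ respectively. ∎

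**Lemma 3.3.** *Let $Q\le G$ be irreducible and noncyclic, and let $Q'\le H$ be parabolic. Suppose that $\rho_H(\mathcal Q)\subset N(Q')$ and that $\mathcal Q_1=\mathcal Q\cap\rho_H^{-1}(Q')$ is nowhere trivial. Then $Q'^\perp\prec Q^\perp$ on $U$.*

*Proof.* We partition $U$ as needed. Since $\mathcal Q$ normalizes $\mathcal Q_1$, the support of $\mathcal Q_1$ in $G$ is a nontrivial normal parabolic of $Q$. It is therefore $Q$. The support lemma, applied to $\rho_G:\mathcal Q\to Q$, shows that $\mathcal Q_1$ is nowhere amenable.

Put $S=s_\omega(Q'^\perp)\le G$, and apply Lemma 3.2 with $G$ and $H$ exchanged. It gives $Q\le S\times S^\perp$, and part (1) excludes $Q\le S$. Hence $Q\le S^\perp$, that is, $S\le Q^\perp$. ∎

**Lemma 3.4.** *(a) If $Q$ is centreless, then $Q^\perp\asymp S$ for some closed $S$. (b) If $P\asymp P'$, then $C(P)\asymp C(P')$, and hence $Z(P)\asymp Z(P')$.*

*Proof.* (a) By taking intersections, we may assume that $Q$ is irreducible and noncyclic. Lemmas 3.2(2) and 3.3 give $Q^\perp\prec S\le Q'^\perp\prec Q^\perp$.

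(b) Write $P=Z(P)\times Q$ and $P'=Z(P')\times Q'$, and work on a witness for $P\prec P'$. Let $Q_i$ be an irreducible factor of $Q$. The kernel of the projection $\mathcal Q_i\to Z(P')$ is nowhere trivial, since $\mathcal Q_i$ is nowhere amenable. So $Q'^\perp\prec Q_i^\perp$ by Lemma 3.3. Intersecting over $i$ and using symmetry gives $Q^\perp\asymp Q'^\perp$. Finally, $C(P)=N(P)\cap Q^\perp$. ∎

*Proof of Theorem 3.1.* **Noncyclic vertices.** Let $F\in\mathcal K_G$ be noncyclic. Then $A=F^\perp\asymp A'$ with $A'$ closed. Put $F'=A'^\perp$. We have $Z(A)\times F\asymp Z(A')\times F'$ and $Z(A)\asymp Z(A')$. Comparing centres shows that $F'$ is centreless and nontrivial.

Suppose $F'=F_1'\times F_2'$ nontrivially. Then $Z(A')\times F_i'=C(A')\cap F_{3-i}'^\perp$ is matched with a nonabelian normal parabolic of $\tilde F$, which must contain $F$. This is impossible for both $i$, since the intersection of the two subgroups is abelian. So $F'\in\mathcal K_H$.

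**Cyclic vertices.** Call a parabolic *saturated* if it contains $R^{\perp\perp}$ whenever it contains a cyclic parabolic $R$. Closed parabolics are saturated. A central cyclic parabolic of a saturated subgroup is closed, by irreducibility of $R^{\perp\perp}$. Call $P$ *good* if $P\asymp P'$ with both saturated. Intersections and centralizers of good subgroups are good, and so are products of commuting abelian good subgroups. Also $Q^\perp$ is good when $Q$ is centreless.

Let $F=\langle v\rangle\in\mathcal K_G$. We show that $\tilde F$ is good, by descending induction on $|\mathrm{st}\,v|$. Write $F^\perp=A\times Q$ with $A=Z(F^\perp)$. Since $G$ is reduced, $A$ is generated by the $u$ with $\mathrm{st}\,u\supsetneq\mathrm{st}\,v$. Each such $\langle u\rangle$ is closed, and $A$ is the product of the groups $\widetilde{\langle u\rangle}$. So $A$ is good, and hence so is $\tilde F=C(A)\cap Q^\perp$.

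Say $\tilde F\asymp M$. Then $M$ is abelian and saturated, and $M=C(C(M))$. So $M$ is the product of the groups $\tilde F'$, where $F'$ ranges over its cyclic parabolics. These are good, by symmetry. Their partners generate $\tilde F$ and equal their own double centralizers. One partner contains $v$, and hence equals $\tilde F$. Thus $M=\tilde F'$, where $F'$ is unique because $H$ is reduced. The subgroup $Z(F^\perp)$ is the product of all $\tilde F_1\subsetneq\tilde F$, so it is matched with $Z(F'^\perp)$.

By symmetry, $\theta_\omega:F\mapsto F'$ is a bijection. It is equivariant and measurable by construction. It preserves adjacency, since distinct $F_1,F_2$ are adjacent exactly when $\tilde F_1\le C(\tilde F_2)$. ∎

## 4. Walls and regions

Let $\Delta$ be a finite graph in which every vertex has a *twin*, that is, another vertex with the same link. Let $v\mapsto\hat v$ be a map from the vertices of $\Gamma$ to $\Delta$ preserving adjacency and non-adjacency. For $S\subset\Delta$ put $G(S)=\langle v:\hat v\in S\rangle$.

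Form a graph $E$ from $G\times\Delta$ by identifying $(g,x)$ with $(gh,x)$ for $h\in G(\mathrm{lk}\,x)$. It is the union of the *chambers* $g\Delta$, which are induced subgraphs. For subsets of $\Delta$, the operations $\mathrm{lk},\perp,\partial$ are taken in $\Delta$. Put $\bar S=G(S)S\subset E$. The link in $E$ of $x\in\Delta$ is $\overline{\mathrm{lk}\,x}$.

A vertex $y\in S$ lies in $g\bar S$ exactly when the shortest element of $gG(S)$ lies in $G(\mathrm{lk}\,y)$. Hence, for $L\subset\Delta$,
$$L\subset g\bar S\iff L\subset S\text{ and }g\in G(L^\perp)G(S)\iff\bar L\subset g\bar S.\tag{1}$$
In particular, $\bar L$ has stabilizer $G(L)\times G(L^\perp)$, and $\bar L^\perp=\overline{L^\perp}$.

Chambers are indexed by the vertices of the universal cover of the Salvetti complex, in which the cosets $gG(S)$ are convex. Let $\mathfrak h$ be the hyperplane dual to an edge $(g,gv)$. Then $J_{\mathfrak h}=g\,\overline{\mathrm{lk}\,\hat v}$ is the set of vertices of $E$ belonging to chambers in both half-spaces. So all chambers that meet a given connected set disjoint from $J_{\mathfrak h}$ lie in one half-space.

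### 4.1 Components

For a connected $C\subset\Delta$ with $L=\partial C$, let $C^*$ be the component of $E\setminus\bar L$ containing $C$. Put $F_C=G(C\cap L^\perp)$ if $|C|\ge2$, and $F_C=1$ otherwise.

**Lemma 4.1.** *The set $C^*$ is invariant under $G(L)\times F_C$, has boundary $\bar L$, and misses $\overline{\Delta\setminus C}$. If $f\in G(L^\perp)$ and $fC^*$ meets $\Delta$, then $f\in F_C$.*

*Proof.* Each generator of $G(L)\times F_C$ preserves $\bar L$ and fixes a vertex of $C$. This gives the first two claims.

Let $\epsilon=[o,o']$ be the base edge of the Bass–Serre tree of $G(C\cup L)*_{G(L)}G(\Delta\setminus C)$. Attach a subtree to each $x\in\Delta$: take $\{o\}$ if $x\in C$, $G(\mathrm{lk}\,x)\epsilon$ if $x\in L$, and $\{o'\}$ otherwise. Extend this equivariantly to $E$. Adjacent vertices get intersecting subtrees, and the subtree of $y$ contains $\epsilon$ exactly when $y\in\bar L$.

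Hence the union of the subtrees attached to $C^*$ meets the subtree $G(L^\perp)\epsilon$ only in $o$. The subtree of any vertex of $\overline{\Delta\setminus C}$ contains $o'$, which gives the third claim. If $fC^*$ meets $\Delta$, then $fo=o$, so $f\in G(C\cap L^\perp)$. If moreover $C=\{x\}$, then $C^*=\{x\}$ and $f\in G(L)\cap G(L^\perp)=1$. ∎

**Lemma 4.2.** *Let $D$ be a component of $E\setminus h\bar S$.*

1. *If $D$ meets $\Delta$, then $C=D\cap\Delta$ is connected and $D\subset C^*$.*
2. *If $D$ misses a chamber, some hyperplane separates that chamber from all chambers meeting $D$.*
3. *$D=gC^*$, where $C$ is a component of $\Delta\setminus S$ or of some $\Delta\setminus\mathrm{lk}\,x$.*

*Proof.* (1) For a component $C$ of $D\cap\Delta$, we have $\overline{\partial C}\subset h\bar S$ by equation (1). So $D\subset C^*$, and $C^*\cap\Delta=C$.

Observe that if $D$ meets $\Delta$ but misses $v^{\pm1}\Delta$, then $C$ misses $\mathrm{lk}\,\hat v$. By Lemma 4.1, $C^*$ then misses $J_{\mathfrak h}$, where $\mathfrak h$ is the hyperplane between these two chambers.

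(2) Apply the observation to a chamber meeting $D$ that is nearest to the given chamber.

(3) Translate so that $\Delta$ is nearest to $hG(S)$ among the chambers meeting $D$. If $h\in G(S)$, use Lemma 4.1. Otherwise apply the observation to the first edge of a shortest path from $1$ to $hG(S)$. Its hyperplane separates $1$ from $hG(S)$. So $C^*$ misses $h\bar S$, and $D=C^*$. Also $\partial C\subset\Delta\cap J_{\mathfrak h}=\mathrm{lk}\,\hat v$. ∎

### 4.2 Walls

Let $X$ be $\Delta$ or $E$. A *wall* is a set $J=\partial D$, where $D$ is a component of the complement of a link. A *side* of $J$ is a component of $X\setminus J$ whose boundary is all of $J$.

Links are walls. Every wall has $J^\perp\neq\emptyset$ and has at least two sides, thanks to twins. Every component $D$ of $X\setminus J$ is a side of the wall $\partial D$. Indeed, if $\partial D\ne J$, then $D$ is a component of $X\setminus\mathrm{lk}\,x$ for $x\in J^\perp$.

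By Lemmas 4.1 and 4.2, the walls of $E$ are the sets $g\bar L$, with $L$ a wall of $\Delta$. The sides of $\bar L$ are the distinct sets $fC^*$, with $C$ a side of $L$ and $f\in G(L^\perp)/F_C$. For $J=g\bar L$ put
$$G_J=gG(L)g^{-1},\qquad F_J=gG(L^\perp)g^{-1}.$$

A wall $M$ *crosses* $J$ if it meets two components of $X\setminus J$. In that case $M^\perp\subset J$ and every side of $M$ meets $J$, so crossing is symmetric. Any wall containing $M$ also crosses $J$, and no wall contains both. A link $\mathrm{lk}\,x$ crosses $J$ exactly when $x\in J$.

Suppose $M$ neither contains nor crosses $J$. Then $J$ meets a unique component $D$ of $X\setminus M$. Some side of $J$ misses $M$ and so lies in $D$. Hence
$$J\subset D\cup\partial D.\tag{2}$$

### 4.3 Regions

Two sets *touch* if they meet or are joined by an edge. A *region* $p$ of $X$ assigns to each wall $J$ a component $p(J)$ of $X\setminus J$, so that any two values touch. Note that $p(\partial p(J))=p(J)$.

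Let $R$ be the finite set of regions of $\Delta$. A *point* is a region of $E$ all of whose values meet one finite set. The set $\mathcal P$ of points depends only on the abstract graph $E$. For $r\in R$, define a point $r^*$ by letting $r^*(g\bar L)$ be the component containing $r(L)$.

**Lemma 4.3.** *The map $(g,r)\mapsto gr^*$ is a bijection $G\times R\to\mathcal P$.*

*Proof.* Let $p\in\mathcal P$. For each hyperplane $\mathfrak h$, choose the half-space containing the chambers that meet $p(J_{\mathfrak h})$. These half-spaces pairwise intersect, and all meet one finite convex set. By Helly's property they have a unique common vertex. For $p=gr^*$ this vertex is $g$, and $r$ is recovered from $r^*(\bar L)\cap\Delta=r(L)$. This proves injectivity.

For surjectivity, assume that the vertex is $1$. Each $p(J)$ meets $\Delta$, since otherwise by Lemma 4.2(2) it would fail to touch some $p(J_{\mathfrak h})$. If connected sets $C,C'\subset\Delta$ do not touch, then $C^*$ misses $\overline{\partial C'}$ and is not contained in $C'^*$, so $C^*$ and $C'^*$ do not touch. By Lemma 4.2(1), the connected sets $p(J)\cap\Delta$ therefore touch pairwise.

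So $r(L)=p(\bar L)\cap\Delta$ defines a region. The set $p(g\bar L)$ touches $r(L)$, which misses $g\bar L$, and hence contains it. Thus $p=r^*$. ∎

From now on, regions of $E$ are always points. Say that $p$ is *near* $J$ if $p(M)$ meets $J$ for every wall $M\not\supset J$. Then $J\subset\partial p(M)$ for every $M\supset J$, as one sees by applying the definition to the wall $\partial p(M)$.

Write such a $p$ as $(z,t)$, where $t$ is its restriction to the walls containing $J$ and $z$ is its restriction to the others. A set meeting $J$ touches any set whose boundary contains $J$. So the regions near $J$ form a product
$$\mathrm{Near}(J)=Z_J\times T_J .$$
A *$J$-move* changes $t$ and keeps $z$. The *block* over a side $B$ of $J$ is $\{t\in T_J:t(J)=B\}$. We record four properties.

* **(N1)** If $M$ neither contains nor crosses $J$, then $p(M)$ is constant on $\mathrm{Near}(J)$.
* **(N2)** Let $J\subset M$. Whether $(z,t)\in\mathrm{Near}(J)$ is near $M$ depends only on $t$. If it is, its $M$-moves are $J$-moves.
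* **(N3)** Let $J,M$ cross and let $p$ be near both. Then $J$-moves preserve nearness to $M$ and the $T_M$-coordinate, and they commute with $M$-moves. Indeed, no wall contains both $J$ and $M$, and every value of an element of $T_J$ is a side of a wall crossing $M$, so it meets $M$.
* **(N4)** An automorphism fixing $J$ pointwise acts trivially on $Z_J$. It also fixes each wall $M$ crossing $J$, each side of $M$, and each element of $T_M$. Indeed, $M=\partial D$ for a component $D$ of $X\setminus\mathrm{lk}\,x$, where $x\in M^\perp\subset J$ and $D$ meets $J$. So $M$ is preserved, as is each component of $X\setminus M$ meeting $J$. Now use (N1).

**Lemma 4.4.** *The point $gr^*$ is near $J$ if and only if $J=g\bar L$ with $r$ near $L$. Moreover*
$$Z_{\bar L}=G(L)\times Z_L,\qquad T_{\bar L}=G(L^\perp)\times T_L,$$
*and $G(L)$ acts trivially on $T_{\bar L}$. The block over $C^*$ is the product of $F_C$ with the block over $C$.*

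*Proof.* Let $r$ be near $L$, and let $M=h\bar N$ be a wall not containing $\bar L$. Then $L\not\subset M$ by (1). If $N\not\supset L$, then $r(N)$ meets $L$. Otherwise $L\subset\partial r(N)$, and $r^*(M)$ contains $L\setminus M$. So $r^*$ is near $\bar L$. This also shows that each of its two coordinates depends only on the corresponding coordinate of $r$.

Conversely, let $r^*$ be near $J=h\bar L$. Suppose a hyperplane $\mathfrak h$ separates $1$ from $h(G(L)\times G(L^\perp))$. Then $r^*(J_{\mathfrak h})$ misses $J$, so $J\subset J_{\mathfrak h}$. By (1), $\mathfrak h$ crosses $hG(L^\perp)$, a contradiction. Thus $J=\bar L$. For a wall $N\not\supset L$, the set $r(N)^*$ meets $\bar L$, so $r(N)$ meets $L$ by Lemma 4.1.

Finally, $G(L^\perp)$ fixes $\bar L$ pointwise. Each generator $v$ of $G(L)$ fixes pointwise the wall $\overline{\mathrm{lk}\,\hat v}$, which crosses $\bar L$. The formulas follow from (N4) and Lemma 4.3. ∎

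### 4.4 Simple connectivity

Consider a set of points together with a collection of moves between them. A *connection* assigns a set $W_p$ to each point and a bijection $W_p\to W_{p'}$ to each move, subject to three rules:

* for each fixed $J$, the bijections of $J$-moves are compatible with composition;
* in (N2), an $M$-move gets the same bijection when regarded as a $J$-move;
* the squares in (N3) commute.

The set is *simply connected* if it is nonempty, connected by its moves, and every connection on it has trivial holonomy.

**Proposition 4.5.** *(a) $\mathcal P$ is simply connected. (b) Each block of $T_J$ is simply connected for the moves along walls strictly containing $J$. (c) For each $y\in J^\perp$, some element of $T_J$ has $\{y\}$ as a value.*

*Proof.* A *bramble* is a family $\beta$ of pairwise touching sides in $\Delta$. A wall is *$\beta$-open* if it meets every member of $\beta$. Let $R_\beta$ be the set of regions having every member of $\beta$ as a value. Put
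$$G_\beta=\langle v:\mathrm{lk}\,\hat v\text{ is }\beta\text{-open}\rangle,\qquad\mathcal P_\beta=G_\beta\times R_\beta .$$
Equip $\mathcal P_\beta$ with the moves along the walls $g\bar L$, for $L$ open. By Lemma 4.4 these moves stay in $\mathcal P_\beta$.

For a wall $L$, let $\nu_L$ be the bramble of sides $D$ that meet $L$ and satisfy $L\subset D\cup\partial D$. By (2), the $\nu_L$-open walls are those containing or crossing $L$. Also $R_{\nu_L}=\mathrm{Near}(L)$. Indeed, a region near $L$ must take the value $D$ on $\partial D$, for each $D\in\nu_L$. Conversely, let $r\in R_{\nu_L}$ and $M\not\supset L$. Either $\partial r(M)$ crosses $L$ or (2) applies to it, and in both cases $r(M)$ meets $L$.

**Claim.** *Every $\mathcal P_\beta$ is simply connected.*

We use induction on the number of open walls. If there are none, then $G_\beta=1$. For each wall, the members of $\beta$ that miss it lie in a single complementary component. This defines the unique element of $R_\beta$.

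Otherwise let $L$ be a minimal open wall. For each side $C$ of $L$, put $\beta_C=\beta\cup\{C\}$. Put also $\nu=\beta\cup\nu_L$ and $\nu_C=\nu\cup\{C\}$. All of these are brambles, and induction applies to $\beta_C$ and $\nu_C$.

Let $C$ be a component of $\Delta\setminus L$ with $\partial C\ne L$. By minimality some $D\in\beta$ misses $\partial C$. Since $D$ meets $L$, it misses $C\cup\partial C$. So $C$ is not a value of any $r\in R_\beta$, and $C$ contains no $\hat v$ with $v\in G_\beta$. In particular $R_\beta=\bigsqcup_C R_{\beta_C}$, where $C$ runs over the sides of $L$.

The generators of $G_\nu$ are those of $G_\beta$ with $\hat v\in L\cup L^\perp$. Any other generator of $G_\beta$ lies in exactly one $G_{\beta_C}$, which also contains its neighbours in $G_\beta$. Hence $G_\beta$ is the fundamental group of a star of groups, with centre $G_\nu$, leaves $G_{\beta_C}$ and edge groups $G_{\nu_C}$.

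The set $\mathcal P_\nu$ is nonempty and has the form $Z'\times T_{\bar L}$. Regard some $t\in T_L$ as its set of values. Then $Z'\times\{t\}=\mathcal P_{\nu\cup t}$, whose open walls are the $\beta$-open walls crossing $L$. By induction this slice is simply connected. Given a connection on $\mathcal P_\nu$, trivialize it on the slice and extend by $\bar L$-moves. The three rules show that this trivializes all moves. So $\mathcal P_\nu$ is simply connected.

Every move in $\mathcal P_\beta$ belongs to a $G_\beta$-translate of $\mathcal P_\nu$ or of some $\mathcal P_{\beta_C}$. Indeed, if $r\in R_{\beta_C}$ is near an open wall $M\ne L$, then $M\not\subset L$, so $C=r(L)$ meets $M$. The nerve of these translates is the Bass–Serre tree of the star of groups. Their nonempty pairwise intersections are translates of the connected sets $\mathcal P_{\nu_C}$. So trivializations can be glued along the tree, and the Claim follows.

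For (a), take $\beta=\emptyset$. For (b), take $C$ together with the values of some $z\in Z_L$. The open walls are then the $M\supsetneq L$ meeting $C$, and $G_\beta=F_C$. For (c), translate $y$ into $L^\perp$ and take $\nu_L\cup\{\{y\}\}$. ∎

## 5. A commensurability criterion

Assume that $\Gamma$ satisfies (E). Then each $k(v)$ is free. Indeed, if $(\mathrm{lk}\,v)^\perp$ contained an edge $e$, then $v$ would be isolated in $\Gamma\setminus e^\perp$.

Choose integer *weights* $w(F)\ge2$ for the conjugacy classes in $\mathcal F_G$. Let $\Delta$ have vertices $(F,i)$, where $F=G_S\in\mathcal F_G$ and $1\le i\le w(F)$, with adjacency given by $\perp$. Put $\hat v=(k(v),1)$. Then $G(\mathrm{lk}(F,i))=F^\perp$. The resulting graph $E=E_G$ is $\mathcal F_G$ with each vertex $F$ replaced by a countably infinite *fibre* of twins. The group $F$ acts freely on this fibre, with $w(F)$ orbits. Walls are unions of fibres.

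**Lemma 5.1.** *Let $J$ be a wall of $E$.*

1. *$J^\perp$ contains no edge, $F_J\in\mathcal F_G$, and $J^\perp$ is the union of the fibres over the vertices $F\le F_J$.*
2. *The $F_J$-set $T_J$ is the vertex set of the universal cover of a finite connected graph $X$ with $\pi_1X=F_J$. The blocks are the components of the preimage of a spanning subgraph $X_0$. Finite blocks are singletons.*

*Proof.* Let $J=\bar L$.

(1) If $L^\perp$ contains an edge, it contains the image of an edge $e$ of $\Gamma$. The image of $\Gamma\setminus e^\perp$ in $\Delta$ is connected and misses $L$. Every $(F,i)$ has a neighbour in this image: otherwise $F^\perp\le G_e^\perp$, and the free group $F$ would contain $G_e\cong\mathbb Z^2$. So $\Delta\setminus L$ is connected, a contradiction. Hence $F_J=\bigcap_{(F,i)\in L}F^\perp$ is free. It is closed and nontrivial, and the description of $J^\perp$ follows.

(2) Take $T_L$ as vertex set. On the block over each side $C$, place a tree and one loop for each generator of $F_C$. This is $X_0$. Join these trees into a spanning tree, and add loops for the remaining generators of $F_J$. This is $X$.

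If $F_C=1$, then $C$ is a singleton or misses $L^\perp$. In either case no wall $M\supsetneq L$ meets $C$, since $\emptyset\ne M^\perp\subset L^\perp$. By Proposition 4.5(b), the block is a singleton. ∎

Suppose that the graph of $H$ also satisfies (E), and choose weights for $H$. Let $\mathbf A$ be a groupoid of isomorphisms among $E_G$ and $E_H$. Assume that it contains the actions of $G$ and $H$ and at least one isomorphism $E_G\to E_H$.

For sides of a wall $J$, write $B\equiv B'$ if some element of $\mathbf A$ fixing $J$ pointwise sends $B$ to $B'$. Each class $\kappa$ is $F_J$-invariant. Let $T_{J,\kappa}$ be the union of its blocks. Call $\mathbf A$ *balanced* if it preserves the numbers
$$\frac{|T_{J,\kappa}/F_J|}{|T_J/F_J|}\qquad\text{and}\qquad\frac{\chi(F_J)}{|T_J/F_J|}.$$

**Theorem 5.2.** *If $\mathbf A$ is balanced, then $G$ and $H$ are commensurable.*

### 5.1 A finite core

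A *folding* $\phi$ sends the points and walls of $E_G$ and $E_H$ to points and walls of these graphs, subject to three conditions.

* **(F1)** For each point $p$, some $\alpha\in\mathbf A$ agrees with $\phi$ on $p$ and on all walls near $p$.
* **(F2)** Each restriction $Z_J\times T_J\to Z_{\phi J}\times T_{\phi J}$ is a product map sending blocks into blocks. It thus induces a map on the sides of $J$.
* **(F3)** For each $J$, some $\alpha\in\mathbf A$ satisfies $\alpha J=\phi J$ and $\alpha B\equiv\phi B$ for all sides $B$ of $J$.

Composites of foldings are foldings.

**Lemma 5.3.** *Let $\alpha\in\mathbf A$ fix $J$ pointwise, and let $B$ be a side of $J$. There is a folding that fixes $J$, applies $\alpha$ to the points with $p(J)=B$, and fixes all other points.*

*Proof.* We define the folding on each wall $M$ of the graph containing $J$, and check the conditions there.

If $M$ crosses $J$, then $\alpha$ fixes $M$ and acts trivially on $T_M$, by (N4). On $\mathrm{Near}(M)$, the value $p(J)$ depends only on the $Z_M$-coordinate. Send $M$ to itself.

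If $M\subset J$, then $\alpha$ acts trivially on $Z_M$, and $p(J)$ depends only on the $T_M$-coordinate. Send $M$ to itself. For $M=J$, the side $B$ goes to $\alpha B\equiv B$. For $M\subsetneq J$, the affected elements of $T_M$ lie in the block over the side containing $J\setminus M$, which $\alpha$ preserves.

In all other cases $p(J)$ is constant on $\mathrm{Near}(M)$, by (N1). Send $M$ to $\alpha M$ if this value is $B$, and to $M$ otherwise. ∎

By Lemma 4.4, the maps $gr^*\mapsto r^*$ and $g\bar L\mapsto\bar L$, together with their analogues for $H$, form a folding. Compose it on $E_H$ with an isomorphism $E_H\to E_G$ from $\mathbf A$. We get a folding that is constant on $G$-orbits and $H$-orbits, and whose image on points is a finite subset of $\mathcal P_G$.

Among all such foldings, choose $\pi$ whose image $\bar R$ on points has the least cardinality. For any folding $\phi$, minimality applied to $\pi\phi\pi$ shows that $\pi\phi$ permutes $\bar R$.

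A *core wall* is a wall $\bar J$ near some $\bar r\in\bar R$, and then $\bar r(\bar J)$ is a *core side*. There are finitely many of each. Replacing $\pi$ by a power, we may assume that it fixes all elements of $\bar R$, all core walls and all core sides.

Distinct core sides $B,B'$ of $\bar J$ are inequivalent. Otherwise let $\phi$ fold $B$ onto $B'$ as in Lemma 5.3. Then $\pi\phi$ maps the finite set $\bar R\cap\mathrm{Near}(\bar J)$ injectively into itself, but its image misses the block over $B$. This is impossible.

By (F3), the fibres of $\pi$ on the sides of any wall $J$ are therefore exactly the classes. Balance now gives:

> **(∗)** For each core side $D$ of $\pi J$, the proportion of $T_J/F_J$ sent into the block over $D$ is a number $\delta(D)>0$ depending only on $D$. The ratio $\chi(F_J)/|T_J/F_J|$ depends only on $\pi J$.

### 5.2 Extending matchings

Given a map $W\to T\times T'$, a *matching* is a subset of $W$ that projects bijectively onto $T$ and onto $T'$. A *block matching* projects bijectively onto one block of each.

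**Lemma 5.4.** *Let $(X,X_0,F,T)$ and $(X',X_0',F',T')$ be as in Lemma 5.1(2), with $F,F'\neq1$ and $\chi(F)/|T/F|=\chi(F')/|T'/F'|$. Assume that $T$ has exactly one infinite block if and only if $T'$ does.*

*Let $W\to T\times T'$ be a map of $(F\times F')$-sets such that $W/F'\to T$ and $W/F\to T'$ have constant finite positive degrees $c,c'$. Then any invariant partition of $W$ into block matchings refines a partition into matchings that is invariant under a finite-index subgroup.*

*Proof.* Put $V=W/(F\times F')$. Lifting the edges of $X_0$ and $X_0'$ along the block matchings gives covers $Y_0\to X_0$ and $Y_0'\to X_0'$. They have degrees $c,c'$ and common vertex set $V$. Their fundamental groupoids on $V$ are identified, since both consist of the orbits of pairs lying in one block matching.

We extend these to covers $Y\to X$ and $Y'\to X'$ whose components partition $V$ in the same way.

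*Case 1: the number of infinite blocks is not one.* If every edge of $X\setminus X_0$ separates $X$, then at least two components of $X_0$ contain cycles. In that event replace $X$ by a double cover that is nontrivial on both; this preserves the hypotheses. So we may assume that $X\setminus X_0$ contains a non-separating edge $e$, and likewise for $X'$.

Lift the remaining edges other than $e$ arbitrarily. Lift $e$ within each resulting component. Then choose one lift of $e$ in each component, and cyclically permute their terminal vertices. This makes $Y$ connected. Do the same for $Y'$.

*Case 2: there is exactly one infinite block.* Let $X_1,X_1'$ be the images of the infinite blocks. Each component of $Y_0$ over $X_1$ has a pair of degrees $(d,d')$ over $X_1,X_1'$. Counting vertices shows that these pairs are proportional to their sum $(c,c')$. Write $(c,c')=n(c_0,c_0')$ with $c_0,c_0'$ coprime.

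The remaining elements of $V$ are the edges of a $(c,c')$-biregular bipartite multigraph on the vertices outside $X_1$ and $X_1'$. Split its vertices into vertices of degree $n$ and apply König's edge-colouring theorem. This decomposes the multigraph into $n$ subgraphs that are $(c_0,c_0')$-biregular. Assign $d/c_0$ of them to each component of degrees $(d,d')$. Lift the remaining edges of $X$ and $X'$ within the resulting subsets of $V$. These subsets are then the components of both $Y$ and $Y'$.

In both cases, corresponding components of $Y$ and $Y'$ have the same Euler characteristic. So they arise from $Y_0$ and $Y_0'$ by adding equally many edges. Up to homotopy, these edges can be slid to form a fixed tree joining the components of $Y_0$, together with loops at one vertex. Hence the identification of fundamental groupoids extends to $Y$ and $Y'$.

Given $u\in W$, a path class starting at its image in $V$ now determines endpoints $t\in T$, $t'\in T'$ and $v\in V$. There is a unique element of the orbit $v$ lying over $(t,t')$. This defines an action of the groupoid on $W$, commuting with $F\times F'$. Its orbits are the required matchings. ∎

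### 5.3 Proof of Theorem 5.2

We will choose a positive integer $N_D$ for each core side $D$. For a point or coordinate $a$, let $\Lambda(a)=\prod_D\{1,\dots,N_D\}$, the product running over the core sides that are values of $a$. Thus $\Lambda(z,t)=\Lambda(z)\times\Lambda(t)$.

For walls $J,J'$ in either graph with $\pi J=\pi J'$, put
$$W_{J,J'}=\{(t,t',\gamma):t\in T_J,\ t'\in T_{J'},\ \pi t=\pi t',\ \gamma\in\Lambda(\pi t)\}.$$
We will partition each $W_{J,J'}$ into matchings.

Such partitions let us lift moves to triples $(p,q,\gamma)$ with $\pi p=\pi q$ and $\gamma\in\Lambda(\pi p)$. By (F1), each wall $M$ near $p$ has a unique partner $M'$ near $q$ with $\pi M'=\pi M$. This correspondence preserves inclusion and crossing. A *lifted $M$-move* replaces the $W_{M,M'}$-coordinate of the triple by another element of its matching, and keeps the remaining data. By (F2), the result is again such a triple.

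Every $M$-move of $p$ has a unique lift, as does every $M'$-move of $q$. By (N3), lifted moves along crossing walls change disjoint sets of coordinates, so they commute. By (N2), the same recipe defines lifted $M$-moves on $W_{J,J'}$ when $M\supsetneq J$.

We construct the numbers $N_D$ and the partitions by descending induction on the core wall $\bar J=\pi J$, ordered by inclusion. We require that:

1. lifted moves along walls $M\supsetneq J$ preserve each matching of $W_{J,J'}$;
2. the partitions are invariant under finite-index subgroups of $G$ and $H$, acting separately on the first and second coordinates.

**Block matchings.** Suppose that all core walls strictly containing $\bar J$ have been treated. Define $\Lambda^-$ and $W^-_{J,J'}$ by omitting the factor indexed by a side of $\bar J$. The lifted moves already defined give a connection over each block of $T_J$, and over each block of $T_{J'}$. By Proposition 4.5(b), their orbits partition $W^-_{J,J'}$ into block matchings.

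**Equalizing degrees.** For a core side $D$ of $\bar J$, let $\bar T_D$ be the set of $T_{\bar J}$-coordinates of elements of $\bar R$ that lie in the block over $D$. For $\bar t\in\bar T_D$, put $\ell(\bar t)=|\Lambda^-(\bar t)|$. Let $n_{J'}(\bar t)$ be the number of elements of $T_{J'}/F_{J'}$ sent to $\bar t$.

Let $F'\le F_{J'}$ be a finite-index subgroup preserving the block matchings. The fibre of $W^-_{J,J'}/F'\to T_J$ over $t$ has cardinality
$$[F_{J'}:F']\;n_{J'}(\pi t)\,\ell(\pi t).$$
Lifted moves identify these fibres along each block. Taking $J=\bar J$, we see that $n_{J'}\ell$ is constant on $\bar T_D$. By (∗), its value there is
$$\delta(D)\,|T_{J'}/F_{J'}|\Big/\sum_{\bar t\in\bar T_D}\ell(\bar t)^{-1}.$$
Choose the integers $N_D$, for the core sides of $\bar J$, proportional to $\delta(D)^{-1}\sum_{\bar t\in\bar T_D}\ell(\bar t)^{-1}$.

Each $W_{J,J'}$ now satisfies the degree hypothesis of Lemma 5.4 in both coordinates, for suitable finite-index subgroups. The Euler characteristic hypothesis holds by (∗). By (F1), the sets $T_J$ and $T_{J'}$ have equally many infinite blocks. So Lemma 5.4 gives matchings satisfying requirement 1.

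**Invariance.** Make this choice for one pair $(J,J')$ in each of the finitely many orbits of the current finite-index subgroups. The ambient group retracts onto $F_J$, killing $G_J$, and $G_J$ acts trivially on $T_J$. So we can pass to normal finite-index subgroups whose wall stabilizers preserve the chosen partitions. Transport the partitions to representatives of the new orbits, using elements of the old subgroups, and extend equivariantly. This gives requirement 2 and completes the induction.

**Conclusion.** Let $W$ be the nonempty set of triples with $p\in\mathcal P_G$ and $q\in\mathcal P_H$. Lifted moves give connections over $\mathcal P_G$ and over $\mathcal P_H$. By Proposition 4.5(a), any component $W_0$ under lifted moves projects bijectively onto both.

A finite-index subgroup of $G\times H$ permutes these components and has finitely many orbits on $W$. So the stabilizer $K$ of $W_0$ in this subgroup has finitely many orbits on $W_0$. By Lemma 4.3, $G$ and $H$ act freely on $\mathcal P_G$ and $\mathcal P_H$. Hence both projections $K\to G$ and $K\to H$ are injective with finite-index image. ∎

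## 6. Proof of Theorem A under condition (E)

The "if" direction follows from [HH1, Proposition 4]. For the converse, let $G,H$ be reduced, let $\Gamma$ satisfy (E), and let $\Omega$ be a coupling. By Theorem 3.1 and Lemma 2.1, the graph of $H$ satisfies (E). Each $\theta_\omega$ restricts to an isomorphism $\mathcal F_G\to\mathcal F_H$.

As a graph over $\mathcal F_G$, the graph $E_G$ does not depend on the weights; only the action does. Discard an invariant null set so that the following holds: whenever some $\theta_\omega$ carries the image of one side to the image of another, this happens on a set of positive measure.

Consider the groupoid of isomorphisms among $\mathcal F_G,\mathcal F_H$ generated by $G$, $H$ and the $\theta_\omega$. Let $\mathbf A$ consist of all their lifts to $E_G,E_H$. We will find weights for which $\mathbf A$ is balanced.

### 6.1 Counting points

A side with more than one vertex is a union of fibres. Singleton sides in one fibre are equivalent. So $\theta_\omega$ acts on the pairs $(J,\kappa)$.

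Let $T^0_{J,\kappa}$ be the set of elements of $T_{J,\kappa}$ with no singleton value. Permutations within fibres fix these elements. Hence $\theta_\omega$ transports these sets, and $h(J,\kappa)=|T^0_{J,\kappa}/F_J|$ does not depend on the weights.

Suppose $t\in T_J$ has a value $\{y\}$. Then $y\in J^\perp$. No wall $M\supset J$ contains $y$, since $J^\perp$ has no edge. So each $t(M)$ is the component containing $y$. By Proposition 4.5(c), such $t$ correspond bijectively to the vertices of $J^\perp$.

Let $Y(J,\kappa)$ be the set of vertices $F_1\le F_J$ whose fibres lie in sides of class $\kappa$. For a conjugation-invariant function $u\ge0$, put $s_u(J,\kappa)=\sum_{F_1\in Y(J,\kappa)/F_J}u(F_1)$. Each $F_1$ is its own normalizer in $F_J$. Therefore
$$|T_{J,\kappa}/F_J|=h(J,\kappa)+s_w(J,\kappa).\tag{3}$$

### 6.2 Local indices

Let $\Sigma$ be a countable union of couplings between groups $K,K'$. Its *index function* is the positive invariant function $\lambda$ such that $m(U/K)=\int_{U/K'}\lambda$ for all invariant $U$.

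Index functions are preserved by equivariant nonsingular maps. Indeed, the measure on an invariant set of finite covolume pushes forward to a measure with invariant density, and the defining identity can be integrated against that density. For RAAGs $K,K'$, Gaboriau's theorem [Ga] says that $b_i^{(2)}(K)=\lambda\, b_i^{(2)}(K')$, and so $\chi(K)=\lambda\chi(K')$.

Suppose that a coupling $\Sigma$ carries an equivariant family of bijections $\theta_\sigma:Y\to Y'$ from a countable $K$-set to a $K'$-set. Each non-null set $\Sigma_{y,y'}=\{\sigma:\theta_\sigma y=y'\}$ is a coupling between the stabilizers. Their index functions define a function $\lambda_y$ on $\Sigma$. We have
$$\Sigma/K'=\bigsqcup_{y'\in Y'/K'}\Sigma_{y,y'}/K'_{y'},\qquad \Sigma/K=\bigsqcup_{y\in Y/K}\Sigma_{y,y'}/K_y .$$
So, for every invariant $u\ge0$ on $Y'$,
$$\sum_{y\in Y/K}\int_{\Sigma/K'}\lambda_y\,u(\theta y)=m(\Sigma/K)\sum_{y'\in Y'/K'}u(y').\tag{4}$$

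Let $\mu$ be the normalized measure on $\Omega/H$.

**Lemma 6.1.** *There is an equivariant family of positive functions $\lambda_F$ on $\Omega/H$, for $F\in\mathcal F_G$, such that whenever $F=F_J$,*
$$\chi(F)=\lambda_F\,\chi(\theta F),\qquad h(J,\kappa)=\lambda_F\,h(\theta(J,\kappa)).\tag{5}$$
*Moreover, if $(\mathsf Tu)(F)=\int\lambda_F\,u(\theta F)\,d\mu$, then*
$$s_{\mathsf Tu}(J,\kappa)=\int\lambda_{F_J}\,s_u(\theta(J,\kappa))\,d\mu .\tag{6}$$

*Proof.* Fix $F,F'$, and put $A=Z(F^\perp)$ and $A'=Z(F'^\perp)$. Let $\bar\Omega_{F,F'}$ be the space of $(A\times A')$-ergodic components of $\{\omega:\theta_\omega F=F'\}$. Give it the $(F\times F')$-invariant measure $\bar m(U)=m(U/A')$.

This space is a countable union of couplings between $F$ and $F'$. To see this, let $U$ witness $A\asymp A'$ and $\tilde F\asymp\tilde F'$. The $F$-translates of $(A\times A')U$ are disjoint, and so are its $F'$-translates. Thus both actions have fundamental domains. For $\Sigma=(\tilde F\times\tilde F')U$ we have
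$$\bar m(\bar\Sigma/F')=m(\Sigma/\tilde F')<\infty,\qquad\int_{\bar\Sigma/F}\lambda^A\,d\bar m=m(\Sigma/\tilde F)<\infty.\tag{7}$$
Here $\bar\Sigma$ is the image of $\Sigma$, and $\lambda^A$ is the index function for $(A,A')$, which is $(F\times F')$-invariant. Restricting to the sets $\{\lambda^A>\varepsilon\}$ gives couplings.

Define $\lambda_F$ by pulling back the index functions of the spaces $\bar\Omega_{F,F'}$. Gaboriau's theorem gives the first identity in (5).

Let $F=F_J$ with $J=\bar L$. The group $\tilde F$ fixes the image of $J$ in $\mathcal F_G$ pointwise, so it preserves each class $\kappa$. We claim that $A\le G_J$. Let $v$ be a generator of $A$. Each $(F_1,i)\in L$ has $F_1\le F^\perp$, so $F_1\perp\langle v\rangle$ or $F_1=\langle v\rangle$. Since $v\notin F$, the second case occurs, and $\hat v\in L$.

Thus $A$ acts trivially on $T^0_{J,\kappa}$ and on $Y(J,\kappa)$. The same holds for $A'$. So the bijections that $\theta$ induces on these sets descend to $\bar\Omega_{F,F'}$.

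Apply (4) to the free $F$-set $T^0_{J,\kappa}$, over any invariant subset of finite covolume on which $\theta(J,\kappa)$ is constant. This gives the second identity in (5).

Now apply (4) to $Y(J,\kappa)$. We check that the index function attached to $F_1\le F$ is $\lambda_{F_1}$. We have $Z(F_1^\perp)\le C(F^\perp)=A\times F$, and since $F$ is free, $Z(F_1^\perp)\le A$. The same holds in $H$. So the relevant part of $\bar\Omega_{F_1,F_1'}$ maps equivariantly and nonsingularly to $\{\theta F_1=F_1'\}\subset\bar\Omega_{F,F'}$, and their index functions agree.

Finally, $\Omega/H$ can be partitioned into countably many sets $\Sigma/\tilde F'$ as above, with $\theta(J,\kappa)$ constant on each $\Sigma$. Summing (4) over them gives (6). ∎

### 6.3 Choosing the weights

Use $\theta^{-1}$ and $\Omega/G$ to define $\mathsf T$ on $\mathcal F_H$ as well. Then $\mathsf T$ is a matrix, a priori with entries in $[0,\infty]$, indexed by the conjugacy classes in $\mathcal F_G\sqcup\mathcal F_H$.

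Similarly, averaging $f(\theta(J,\kappa))$ defines a stochastic matrix $\mathsf Q$, indexed by the $G$-orbits and $H$-orbits of pairs $(J,\kappa)$. Both matrices are finite in size and have symmetric support. Their irreducible blocks are the $\mathbf A$-orbits.

For noncyclic $F$ put $w(F)=-\chi(F)$. For cyclic $F$ put $w(F)=\max\{h(J,\kappa):F_J=F\}$, provided this is positive. Call these vertices *pinned*. By (5), they form an $\mathbf A$-invariant set on which $w(F)=\lambda_F\,w(\theta F)$. In particular $\mathsf Tw=w$ there.

However we define $w$ on the other vertices, the ratios $\chi(F_J)/w(F_J)$ and $h(J,\kappa)/w(F_J)$ are $\mathbf A$-invariant, since they vanish when $F_J$ is not pinned. By (3), it remains to make $s_w(J,\kappa)/w(F_J)$ invariant.

If $F_J$ is cyclic, this ratio is $1$ or $0$ according as $Y(J,\kappa)$ is nonempty or empty, so it is invariant. On the pairs with $F_J$ noncyclic, put $\mathsf Du=s_u/|\chi(F_J)|$. Equations (5) and (6) give
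$$\mathsf D\mathsf T=\mathsf Q\mathsf D.\tag{8}$$

Let $\mathcal O$ be an $\mathbf A$-orbit of unpinned vertices. If no member lies in a noncyclic $F_J$, put $w=1$ on $\mathcal O$; this contributes nothing to $\mathsf Dw$. Otherwise every member does, and (8) shows that the entries of $\mathsf T$ on $\mathcal O$ are finite. Let $w|_{\mathcal O}$ be a positive Perron–Frobenius eigenvector of this block.

For every orbit $\mathcal O$, pinned or not, (8) now shows that $\mathsf D(w1_{\mathcal O})$ is zero or a nonnegative eigenvector of $\mathsf Q$. A nonnegative eigenvector of an irreducible stochastic matrix is constant. Summing over $\mathcal O$, we find that $\mathsf Dw$ is $\mathbf A$-invariant.

This invariance is a system of rational linear equations in the unpinned weights. It has a positive real solution, so it has a positive rational one. Multiply all weights, pinned ones included, by a common integer so that they become integers at least 2. Then $\mathbf A$ is balanced, and Theorem 5.2 shows that $G$ and $H$ are commensurable. ∎

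## 7. Triangle-free graphs

A triangle-free graph satisfies (E) if it is connected or has no edges. To treat the remaining graphs, we need to control the index $\lambda=m(\Omega/G)/m(\Omega/H)$ of a coupling.

**Lemma 7.1.** *Let $\Gamma$ be connected and triangle-free, with $G_\Gamma$ centreless. Then every self-coupling of $G_\Gamma$ has index 1.*

*Proof.* If $\Gamma$ contains a cycle, then $\chi(G_\Gamma)=b_1(\Gamma)\ne0$, and Gaboriau's theorem applies.

Otherwise $\Gamma$ is a tree of diameter at least 3. Let $I$ be its set of non-leaf vertices, and put $d(v)=\deg v-1$. Up to conjugacy, the vertices of $\mathcal F_G$ are $\langle v\rangle$ and $F_v=\langle v\rangle^\perp$, for $v\in I$. Regard $\mathsf T$ from Lemma 6.1 as an operator on functions on $I$, and put
$$\mathsf Du(v)=d(v)^{-1}\sum_{v'\in I\cap\,\mathrm{lk}\,v}u(v').$$
Summing (6) over $\kappa$ gives $\mathsf D\mathsf T=\mathsf Q\mathsf D$ with $\mathsf Q$ stochastic. Every vertex of $I$ has a neighbour in $I$. So the norms of $\mathsf T^n1$ are bounded above and away from zero.

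By (7), the index function for the stabilizer $\langle v\rangle\times F_v$ is $\lambda_{\langle v\rangle}\lambda_{F_v}$. Apply (4) to $\Omega$ and the set of cyclic vertices. Using (5), we obtain
$$\sum_{v\in I}d(v)\,\mathsf Tu(v)=\lambda\sum_{v\in I}d(v)\,u(v).$$
So the norms of $\mathsf T^n1$ are comparable to $\lambda^n$. Hence $\lambda=1$. ∎

*End of the proof of Theorem A.* Let $G,H$ be reduced, with a coupling of index $\lambda$. Suppose $\Gamma$ is triangle-free, is disconnected and has an edge. Write
$$G=G_1*\dots*G_k*\mathbb F_r,\qquad H=H_1*\dots*H_l*\mathbb F_s,$$
where $\mathbb F_r,\mathbb F_s$ are free and the other factors have connected graphs with an edge. These other factors have $b_1^{(2)}=0$ [DL]. So $k+r-1=\lambda(l+s-1)>0$, and $\lambda$ is rational.

By the first paragraph of the proof of Lemma 2.1, the components of $\mathcal K_G$ containing an edge correspond to the conjugates of the $G_i$. The same holds for $H$. Theorem 3.1 thus gives equivariant bijections between these conjugates, and hence couplings between factors. By Section 6, coupled factors are commensurable.

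Fix a commensurability class of factors. Choose a group $K$ embedded with finite index at least 2 in each $G_i$ and $H_j$ of this class. We can arrange that, summing over the class,
$$\sum_i[G_i:K]^{-1}=\lambda\sum_j[H_j:K]^{-1}.\tag{9}$$
Indeed, suppose first that the class contains some $\mathbb Z\times\mathbb F_n$. Then $K$ embeds in itself with any index, so we can rescale either side. Otherwise Lemma 7.1 shows that every coupling between $G_i$ and $H_j$ has index $[H_j:K]/[G_i:K]$. Then (9) follows from (4).

Take $n$ sufficiently divisible. Let each $G_i$ act on $n$ points, with all stabilizers conjugate to its chosen subgroup $K$. We can make the resulting $G$-action transitive. If $r\ge1$, let a free generator act as an $n$-cycle. If $r=0$, arrange the orbits of $G_1$ and $G_2$ as the vertices of a connected biregular bipartite multigraph with $n$ edges. Such a multigraph exists because both degrees are at least 2, so components can be merged by exchanging endpoints of edges on cycles.

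By Kurosh's theorem, a point stabilizer is the free product of a free group and $n\sum_i[G_i:K]^{-1}$ copies of each $K$. Its first $\ell^2$-Betti number is $n(k+r-1)$. Do the same for $H$, with $\lambda n$ points. By (9), the two subgroups have the same number of copies of each $K$. Their first $\ell^2$-Betti numbers agree, so their free ranks agree. They are therefore isomorphic. ∎

## 8. Proof of Theorem C

Build $\Gamma_k$ from a triangle $u_1u_2u_3$ and two non-adjacent vertices $a,b$, each joined to all the $u_i$. For each $i$, add $k$ paths $a-c-d-b$, and join their new vertices $c,d$ to $u_i$. These graphs are reduced. Put $G=G_{\Gamma_1}$ and $H=G_{\Gamma_2}$.

**They are measure equivalent.** We have $G_{\Gamma_k}=N_k\rtimes\mathbb Z^3$. Here $N_k$ is the amalgam over $\langle a,b\rangle$ of copies of $\langle a,c,d,b\rangle$, indexed by the $\mathbb Z^3$-set
$$S_k=\bigsqcup_{i}(\mathbb Z^3/\mathbb Zu_i)\times\{1,\dots,k\}.$$

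The group $\mathbb Z^2+\sqrt2\,\mathbb Z^2$ acts ergodically on $\mathbb R^2$, so sets of equal finite measure are equidecomposable under it. Hence $\sqrt2\,\mathbb Z^2$ has a measurable fundamental domain $X_1\sqcup X_2$ in which each $X_j$ is a fundamental domain for $\mathbb Z^2$. For almost every $x\in\mathbb R^2$, the relation $x-n-\sqrt2\,n'\in X_j$ defines a bijection $n\mapsto(n',j)$.

Apply this in the three coordinate planes. We obtain bijections $S_1\to S_2$, and so isomorphisms $\phi_x:N_1\to N_2$, for $x\in\mathbb R^3$. They satisfy
$$\phi_{x+n+\sqrt2n'}=n'\circ\phi_x\circ n^{-1}\qquad(n,n'\in\mathbb Z^3).$$
For $g\in N_1$ and $g'\in N_2$, define actions on $\mathbb R^3\times N_2$ by
$$(g,n)(x,y)=(x+n,\ \phi_{x+n}(g)\,y),\qquad(g',n')(x,y)=(x+\sqrt2\,n',\ n'(y)\,g'^{-1}).$$
These are commuting free measure-preserving actions of $G$ and $H$. Their fundamental domains are $[0,1)^3\times\{1\}$ and $[0,\sqrt2)^3\times\{1\}$.

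**They are not commensurable.** Suppose $\psi$ is an isomorphism between finite-index subgroups of $G$ and $H$. Every cyclic parabolic of these groups is closed, and $\widetilde{\langle u_i\rangle}=\langle u_i\rangle$. Apply Theorem 3.1 to the countable coupling defined by $\psi$. It gives a $\psi$-equivariant isomorphism $\theta$ of extension graphs.

The translates of $u_1u_2u_3$ are the only triangles with two non-adjacent common neighbours. After composing with an automorphism of $H$, we may therefore assume that $\theta\langle u_i\rangle=\langle u_i\rangle$. Then $\psi(u_i^{n_i})=u_i^{\pm n_i'}$ for some positive integers $n_i,n_i'$.

Apply Section 4.2, with $\Delta$ obtained from $\Gamma_k$ by giving every vertex a twin. The common link of $u_2$ and $u_3$ is a wall. On its sides, $\langle u_2,u_3\rangle$ has one fixed point and $k$ free orbits. Counting the orbits of $\langle u_2^{n_2},u_3^{n_3}\rangle$ through $\theta$ gives $n_2n_3=2n_2'n_3'$.

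The same holds for the other two pairs of indices. Hence $(n_1/n_1')^2=2$, which is impossible. ∎
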